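\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rank}{\operatorname{rank}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{example}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title[Smoothness of the density of states]{Smoothness of the density of states of the Anderson model at every disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integrated density of states of the Anderson model on $\Z^d$ with uniformly distributed potential is infinitely differentiable at every energy, for every $d\geq2$ and every strength of the disorder. This answers a question posed by Simon in 1984. For a Gaussian potential of any variance, we show that the density of states is real analytic and that the averaged Green function decays exponentially. The proofs replace the real random potential by an absorbing one, at a cost smaller than any power of the absorption.
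\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Throughout this paper $d\geq2$, and
\begin{equation}\label{model}
H=H_0+V,\qquad (H_0u)(x)=\sum_{|y-x|_1=1}u(y),
\end{equation}
is the Anderson model on $\ell_2(\Z^d)$. The values $V(x)$ are independent real random variables with a common law $\mu$, which includes the coupling constant. We write $H_\Lambda$ for the compression of $H$ to a finite set $\Lambda$, and $G(x,y;z)$ for the matrix of $(H-z)^{-1}$. The \emph{density of states} (DOS) is the probability measure $\nu$ given by
$$
\int g\,d\nu=\lim_{\Lambda\uparrow\Z^d}\frac{1}{|\Lambda|}\Tr g(H_\Lambda)=\E\langle\delta_0,g(H)\delta_0\rangle,\qquad g\in C_c(\R),
$$
where the limit is taken along cubes and exists almost surely \cite{AW}. Its distribution function $N(E)=\nu((-\infty,E])$ is the \emph{integrated} density of states. Azamov, McDonald, Sukochev and Zanin \cite{AMSZ} expressed the DOS of a Schr\"odinger operator as a Dixmier trace, and the lattice version of their formula \cite{AHMSZ} reads
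$$
\Tr_\omega\big(g(H)M_{\langle x\rangle}^{-d}\big)=\frac{|S^{d-1}|}{d}\int g\,d\nu .
$$
Among the main questions about the DOS recalled in \cite{AMSZ} is that of its regularity, which is our subject.

The function $N$ is always continuous \cite{DS}, and for bounded potentials it is log-H\"older continuous \cite{CS,BK}. Wegner \cite{We} showed that it is Lipschitz if $\mu$ has a bounded density. Physicists have long expected much more \cite{ET,We}: the DOS should have no singularity at the mobility edge, where localised states are believed to give way to extended ones. Simon \cite[Problem 12C]{Si84} asked whether $N$ is a $C^\infty$ function in the Anderson model at all couplings.

For $d=1$ the answer is positive \cite{ST,CK}. In higher dimensions, analyticity or smoothness has been proved at large disorder or large energy \cite{CFS,BCKP,KKN}, and for smooth densities in the region of localisation \cite{DKM}. The results known to us outside these regimes concern distributions built from the exactly solvable Cauchy law \cite{Ll}, or close to it. See \cite{AK} for the Bethe lattice, and \cite{DFS,FH} for recent work.

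Our main result requires neither large disorder, nor localisation, nor smoothness of $\mu$.

\begin{thm}\label{T:main}
Suppose that $\mu$ has no atoms and has finite moments of all orders. Suppose also that $\mu$ dominates a positive multiple of Lebesgue measure on an open interval $I$. Then $N$ is infinitely differentiable on $I+(-2d,2d)$.
\end{thm}

For Anderson's original distribution this interval is the interior of the spectrum. A short additional argument at its two endpoints answers Simon's question.

\begin{thm}\label{T:uniform}
Let $\lambda>0$ and let $\mu$ be uniform on $[-\lambda,\lambda]$. Then $N\in C^\infty(\R)$.
\end{thm}

For analytic densities, such as the Gaussian, we obtain more.

\begin{thm}\label{T:analytic}
Suppose that $\mu$ has a density $p$ which is strictly positive on $\R$ and extends holomorphically to a strip around $\R$, with $|p(v)|\leq C(1+|v|)^{-2}$ there. Then every $E_0\in\R$ is the centre of a disc to which all the functions $\E G(0,x;\cdot)$ continue holomorphically from the upper half-plane $\C_+$. On this disc
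$$|\E G(0,x;z)|\leq C'e^{-c|x|},\qquad x\in\Z^d,$$
for some $C',c>0$. In particular, $N$ is real analytic on $\R$.
\end{thm}

The Cauchy law suggests what to look for.

\begin{example}[Lloyd \cite{Ll}]
If $d\mu=\pi^{-1}\gamma(v^2+\gamma^2)^{-1}dv$, then $\E(H-z)^{-1}=(H_0-i\gamma-z)^{-1}$ for $z\in\C_+$.
\end{example}
\begin{proof}
In finite volume the resolvent is a bounded holomorphic function of each $V(x)$ in the lower half-plane. By Poisson's formula, averaging over $V(x)$ amounts to setting $V(x)=-i\gamma$. Now let the volume grow.
\end{proof}

Thus Cauchy disorder is equivalent to absorption, and absorption makes the DOS smooth. Such an identity, valid for all bounded holomorphic functions of $V(x)$, forces $\mu$ to have heavy tails. However, the determinant of $H_\Lambda-z$ depends on $V(x)$ only through a factor $V(x)-\Sigma_x$, and averaging over the \emph{surrounding} sites can effectively confine $\Sigma_x$ to a small disc. It then suffices to imitate absorption on that disc. We show that absorption of strength $\gamma$ can be imitated with an error $O(\gamma^K)$, for any $K$ (Section~\ref{S:absorption}). This produces only a sparse random set of absorbing sites, and in Section~\ref{S:ucp} we prove that such a set is enough.

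Several ingredients are familiar. Deforming the contour of integration over the potential goes back to \cite{ET,CFS}. The propagation of solutions along cones underlies \cite{CS,DS}. Ding and Smart \cite{DiSm} used randomness to compensate for the failure of unique continuation on the lattice. Our argument for this is different, and is a generic rank computation of the kind found in \cite{Mu}.

Our constants are not uniform as the disorder tends to zero. We do not treat Bernoulli potentials or operators on $\R^d$.

\section{Examples}

We first apply the theorems, borrowing a few elementary facts from Section~\ref{S:prelim}.

\subsection{Distributions of full support}
If $\mu$ has a continuous positive density and finite moments, then Theorem~\ref{T:main} applies to every bounded interval $I$, so $N\in C^\infty(\R)$. The density of $\mu$ need not be differentiable anywhere. For Gaussian $\mu$, of any variance, Theorem~\ref{T:analytic} shows that $N$ is real analytic.

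\subsection{The uniform distribution}
Here the spectrum is $[-2d-\lambda,2d+\lambda]$. Near its endpoints we use the known localisation at band edges, in the following form. There are $s\in(0,1)$, $C,c>0$ and a neighbourhood $U$ of the two endpoints such that
\begin{equation}\label{FM}
\E|G_\Lambda(x,y;E)|^s\leq Ce^{-c|x-y|}
\end{equation}
for all finite $\Lambda$, all $x,y\in\Lambda$ and all $E\in U$. This is the conclusion of the finite-volume criterion \cite[Theorem 1.1]{ASFH}. Its hypothesis follows from the Lifshitz tail estimate \cite{Si85} and the Combes--Thomas bound, since passing to a subset of a cube only moves the extreme eigenvalues inwards; see also \cite{AW}.

\begin{proof}[Proof of Theorem~\ref{T:uniform}, assuming Theorem~\ref{T:main}]
It remains to prove smoothness on $U$. Fix $j\geq1$ and let $E$ range over a compact subset of $U$. We verify the hypothesis of Lemma~\ref{L:differences}.

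Let $n_\Lambda(E)$ be the expected number of eigenvalues of $H_\Lambda$ below $E$. If $0\notin\Lambda$, then additivity of inertia under Schur complements gives
$$
\xi_\Lambda(E):=n_{\Lambda\cup\{0\}}(E)-n_\Lambda(E)=\E\,F\Big(E+\sum_{y,y'}G_\Lambda(y,y';E)\Big).
$$
Here $F$ is the distribution function of $\mu$, and $y,y'$ run over the neighbours of $0$ in $\Lambda$. We have $|F(t)-F(t')|\leq C|t-t'|^{s/2}$. The resolvent identity, the Cauchy--Schwarz inequality and \eqref{FM} therefore give $|\xi_\Lambda-\xi_{\Lambda\cap[-L,L]^d}|\leq Ce^{-c'L}$. Build a large cube one site at a time in lexicographic order, and divide by its volume. In the limit we obtain
$$|N(E)-\xi_{P_L}(E)|\leq Ce^{-c'L},$$
where $P_L$ consists of the sites of $[-L,L]^d$ which precede $0$. Take $L=\lceil\log^2(1/h)\rceil$. It now suffices to prove $|\Delta_h^jn_\Lambda(E)|\leq Ch^{j/2}$ for $\Lambda=P_L$ and $\Lambda=P_L\cup\{0\}$.

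Put $\gamma=h^{1/4}$. By Cauchy's theorem we may replace $\mu$ by $\alpha+\sigma$, where $\alpha$ is the uniform law on $[-\lambda,\lambda]-i\gamma$, and $\sigma$ is $dv/2\lambda$ on the two vertical segments joining this interval to $\pm\lambda$. With $\Phi_\Lambda$ as in \eqref{defPhi},
$$
\E\Phi_\Lambda(V,z)=\sum_{X\subset\Lambda}\int\Phi_\Lambda(W,z)\,d\sigma^X d\alpha^{\Lambda\setminus X}(W).
$$
The total variation of $\sigma$ is $\gamma/\lambda$. For bounded $z$, iterating \eqref{schur} gives
$$\sum_x\log|\im W(x)|\leq\re\Phi_\Lambda\leq C|\Lambda|,\qquad |\im\Phi_\Lambda|\leq\pi|\Lambda|.$$
Since $|\Lambda|$ is at most a power of $\log(1/h)$, the terms with $|X|>2j$ sum to $O(\gamma^{2j})=O(h^{j/2})$.

Suppose that $|X|\leq2j$, and extend $u\in\ell_2(\Lambda)$ by zero. The set $\Lambda$ lies between $[-L,-1]\times[-L,L]^{d-1}$ and $[-L,0]\times[-L,L]^{d-1}$. Starting at $x\in X$, iterate \eqref{cone}, in the direction $e_1$ if $x_1<-L/2$ and in the direction $-e_1$ otherwise. We leave $X$ after at most $2j$ steps, having used the equation only at points of $\Lambda$. Hence Lemma~\ref{L:gap} applies with $A=\Lambda\setminus X$ and with $M$ independent of $h$. The $j$-th differences of these terms thus sum to $O(|\Lambda|(h/\gamma)^j)=O(h^{j/2})$. Finally, $\E\im\Phi_\Lambda(V,E+i\eta)\to-\pi n_\Lambda(E)$ as $\eta\downarrow0$.
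\end{proof}

\section{Preliminaries}\label{S:prelim}

On $\Z^d$ we write $|x|$ for the maximum norm and $e_1,\dots,e_d$ for the coordinate vectors. The symbol $\chi_A$ denotes both the indicator of $A$ and the corresponding projection. The $j$-th forward difference with step $h$ in the energy variable is $\Delta_h^j$.

\subsection{Dissipative potentials}
Let $\Lambda$ be finite. A complex potential $W$ on $\Lambda$ is \emph{dissipative} if $\im W\leq0$. Let $H_{\Lambda,W}$ be the compression of $H_0+W$ to $\Lambda$. Then
\begin{equation}\label{ward}
-\im\langle u,(H_{\Lambda,W}-z)u\rangle=\sum_{x\in\Lambda}(\im z-\im W(x))|u(x)|^2 .
\end{equation}
For $z\in\C_+$ the spectrum of $H_{\Lambda,W}-z$ therefore lies in the open lower half-plane. Taking the argument in $(-\pi,0)$, we define
\begin{equation}\label{defPhi}
\Phi_\Lambda(W,z)=\Tr\log(H_{\Lambda,W}-z).
\end{equation}
Since $N$ is continuous,
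\begin{equation}\label{NfromPhi}
N(E)=-\frac1\pi\lim_{\eta\downarrow0}\lim_{\Lambda\uparrow\Z^d}\frac1{|\Lambda|}\E\im\Phi_\Lambda(V,E+i\eta).
\end{equation}

For $y\in\Lambda$ let $\psi_y$ be the indicator of the set of its neighbours in $\Lambda$, and put
$$\Sigma_y=z+\langle\psi_y,(H_{\Lambda\setminus\{y\},W}-z)^{-1}\psi_y\rangle\in\C_+.$$
This does not depend on $W(y)$, and it is holomorphic in the other values of $W$. The Schur complement formula gives $G_{\Lambda,W}(y,y;z)=(W(y)-\Sigma_y)^{-1}$ and
\begin{equation}\label{schur}
\Phi_\Lambda(W,z)=\Phi_{\Lambda\setminus\{y\}}(W,z)+\log(W(y)-\Sigma_y).
\end{equation}
The branches agree, as one sees by letting $z\to i\infty$. In particular, changing a dissipative potential at one site changes $\im\Phi_\Lambda$ by at most $\pi$.

\begin{lemma}\label{L:gap}
Let $0<\gamma\leq1\leq M$ and $E\in\R$. Let $W$ be dissipative, with $\im W\leq-\gamma$ on $A\subset\Lambda$. Suppose that
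$$\|u\|\leq M\big(\|\chi_Au\|+\|(H_{\Lambda,W}-E)u\|\big),\qquad u\in\ell_2(\Lambda).$$
If $h,\eta>0$ and $jh+\eta\leq\gamma/(8M^2)$, then
$$|\Delta_h^j\Phi_\Lambda(W,E+i\eta)|\leq C_j|\Lambda|(hM^2/\gamma)^j.$$
\end{lemma}
\begin{proof}
Let $u$ be a unit eigenvector whose eigenvalue is at distance $t$ from $E$. By \eqref{ward}, $\gamma\|\chi_Au\|^2\leq t$. Hence $1\leq M(\sqrt{t/\gamma}+t)$, which forces $t\geq\gamma/(4M^2)$. Now differentiate \eqref{defPhi} $j$ times.
\end{proof}

\subsection{Propagation along cones}
Let $D=\{e_1,2e_1,e_1\pm e_2,\dots,e_1\pm e_d\}$, a set of $2d$ points. If $f=(H_0+W-E)u$, then solving the equation at $x+e_1$ for $u(x)$ gives
\begin{equation}\label{cone}
|u(x)|\leq\big(2d+|W(x+e_1)-E|\big)\max\Big\{|f(x+e_1)|,\ \max_{y\in x+D}|u(y)|\Big\}.
\end{equation}

\subsection{A criterion for smoothness}
We use the classical description of H\"older--Zygmund spaces by differences; see \cite[Chapters 2 and 6]{DL}.

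\begin{lemma}\label{L:differences}
Let $f$ be continuous on $\R$. Suppose that $|\Delta_h^jf(E)|\leq Ch^{j/2}$ for all $E$ in an open set $U$ and all $0<h<h_0$. Then $f\in C^k(U)$ for every integer $k<j/2$.
\end{lemma}

\section{Unique continuation estimates}\label{S:ucp}

A solution of a lattice Schr\"odinger equation may vanish on a set of positive density. We show that this does not happen for generic potentials, and then make the statement quantitative.

For a cube $Q$, let $Q^+$ be the concentric cube with one more layer of sites. Call $Y\in\R^Q$ \emph{generic} if, for all $P\subset Q$ and $S\subset Q^+$, the rank of $\chi_P(H_0+Y)\chi_S$ is the largest attained on $\R^Q$. The generic potentials form an open set. Its complement lies in the zero set of a nonzero polynomial, and so is null for any product of measures without atoms.

\begin{lemma}\label{L:rank}
Let $Y$ be generic, and let $(H_0+Y)u=0$ on a cube $P\subset Q$. Put $S=\{x\in P^+:u(x)\neq0\}$. Then at most $4d^2|S\setminus P|$ edges join $S$ to $P\setminus S$.
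\end{lemma}
\begin{proof}
Let $T=\chi_P(H_0+Y)\chi_S\colon\C^S\to\C^P$, and let $x\in S\cap P$. Since $Tu=0$ and $u(x)\neq0$, the vector $\delta_x$ is not in the row space of $T$. If it were not in the range of $T$ either, then adding $1$ to $Y(x)$ would increase the rank. Thus the range contains $\C^{S\cap P}$. With $T'=\chi_{P\setminus S}H_0\chi_S$, it follows that
$$|S\cap P|+\rank T'=\rank T\leq|S|.$$
The number of edges in question is $\Tr(T'^*T')\leq(2d)^2\rank T'$.
\end{proof}

\begin{lemma}\label{L:thick}
Let $\rho_1>0$ and let $n\geq n_0(d,\rho_1)$. Let $Q$ be a cube made of $(2n+1)^d$ cubic cells of side $\ell=n^2$, and let $Y\in\R^Q$ be generic. If $(H_0+Y)u=0$ on $Q$ and $u$ has at least $\rho_1\ell^d$ zeros in every cell, then $u$ vanishes on the central cell.
\end{lemma}
\begin{proof}
Join each ordered pair of sites of a cell by the path which adjusts the coordinates one after another. Every edge is used by at most $\ell^{d+1}$ pairs. So a cell which contains $s$ points of the support of $u$ contains at least $\rho_1s/\ell$ edges joining the support to its complement.

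Let $Q_i$ consist of the central cell and $i$ layers of cells around it, and let $s_i$ be the number of points of the support in $Q_i$. Apply Lemma~\ref{L:rank} to each of the $\ell$ concentric cubes $P$ with $Q_i\subset P\subsetneq Q_{i+1}$. The shells $P^+\setminus P$ partition $Q_{i+1}\setminus Q_i$, so summing gives
$$\rho_1s_i\leq4d^2(s_{i+1}-s_i).$$
Therefore $(1+\rho_1/4d^2)^ns_0\leq s_n\leq(2n+1)^dn^{2d}$. For large $n$ this forces $s_0=0$.
\end{proof}

Tile $\Z^d$ periodically by translates of a cube $B$, which we call \emph{blocks}, and fix $\rho>0$. Consider a random pair $(Y,A)$, consisting of a real potential and a subset of $\Z^d$. We call it \emph{admissible} if its restrictions to the blocks are independent, the law of $Y$ on each block is at most $2\mu^B$, and $A$ meets each block with probability at least $\rho$. We do not assume that $Y$ and $A$ are independent of each other.

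\begin{prop}\label{P:ucp}
Suppose that $\mu$ has no atoms and has finite moments of all orders. Given $B$, $\rho$, $E_0\in\R$ and $K\geq1$, there are a neighbourhood $U$ of $E_0$ and $\gamma_0>0$ with the following property. Let $(Y,A)$ be admissible, $E\in U$, $0<\gamma<\gamma_0$ and $x\in\Z^d$. Then, with probability at least $1-\gamma^K$, every function $u\colon\Z^d\to\C$ satisfies
\begin{equation}\label{observe}
|u(x)|\leq\gamma^{-1}\max_{|y-x|\leq\log(1/\gamma)}r_u(y),\qquad r_u:=\chi_A|u|+|(H_0+Y-E)u|.
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: a fixed scale.} Let $n$ be large and $T=2n^3$. Take a cube $Q$ as in Lemma~\ref{L:thick} whose central cell contains $x$. Then $Q$ lies within distance $T$ of $x$. Put $\rho_1=\rho/(4|B|)$, and call $A$ \emph{thick} if it has at least $\rho_1\ell^d$ points in each cell. Each cell contains at least $\ell^d/(2|B|)$ blocks. By Hoeffding's inequality, $A$ fails to be thick with probability at most $\frac12e^{-cn^{2d}}$, where $c>0$ does not depend on $n$.

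Suppose that $A$ is thick and that $Y-E$ is generic on $Q$. By Lemma~\ref{L:thick}, the functional $u\mapsto u(x)$ vanishes on the kernel of the map
$$u\longmapsto\big(u|_{A\cap Q},\ ((H_0+Y-E)u)|_Q\big),\qquad u\in\C^{Q^+}.$$
Hence, for some finite $M$ and all $u$,
\begin{equation}\label{good}
|u(x)|\leq M\max_Qr_u .
\end{equation}
The rank of this map is constant on the generic set, so its pseudoinverse is continuous there. Thus $M$ can be taken locally bounded as a function of the generic potential $Y-E$. There are finitely many choices of $A\cap Q$, the law of $Y|_Q$ is at most $2^{|Q|}\mu^Q$, and $Y-E_0$ is generic for $\mu^Q$-almost every $Y$. We can therefore fix $M\geq1$ and $U\subset(E_0-1,E_0+1)$, depending on $n$ but not on the admissible pair, such that for each $E\in U$ the bound \eqref{good} fails with probability at most $e^{-cn^{2d}}$. Call $x$ \emph{good} if \eqref{good} holds for all $u$.

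\emph{Step 2: paths.} Let $m=\lfloor\varepsilon\log(1/\gamma)\rfloor$. Consider the $(2d)^m$ paths $x=x_0,\dots,x_m$ with increments in $D$. The \emph{weight} of a path is
$$\prod_{i<m}\big(2d+|Y(x_i+e_1)-E|\big).$$
The sites $x_i+e_1$ are distinct and lie in at most $m$ blocks. So the moment of order $2K+4$ of the weight is at most $C_1^m$, where $C_1$ depends only on $d,\mu,E_0,K$. Choose $\varepsilon\leq1/4$ with $\varepsilon\log(2dC_1)\leq1$. By Markov's inequality, the probability that some path has weight above $\gamma^{-1/2}$ is at most $(2dC_1)^m\gamma^{K+2}\leq\gamma^{K+1}$.

Along a given path, the events that $x_i$ is good, for $i$ divisible by $4T$, depend on disjoint sets of blocks. The probability that some path has no good site is therefore at most
$$(2d)^m\exp\Big(-cn^{2d}\frac{m}{4T}\Big)\leq\big(2d\,e^{-cn/8}\big)^m .$$
This is where we use $d\geq2$. Fix $n$ so large that the right side is $O(\gamma^{K+1})$.

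Outside these two events, iterate \eqref{cone} from $x$, each time moving to a site where the maximum is attained. Stop at a good site, or when the maximum is attained by $f$. This takes at most $m$ steps and gives
$$|u(x)|\leq M\gamma^{-1/2}\max_{|y-x|\leq2m+T}r_u(y).$$
For small $\gamma$ this implies \eqref{observe}.
\end{proof}

\section{An absorption formula}\label{S:absorption}

Let $I$ be as in Theorem~\ref{T:main} and let $E_0\in I+(-2d,2d)$. The DOS of $H_0$ has a smooth positive density on $(-2d,2d)$ away from finitely many points. So we can choose $v_0\in I$ such that
$$g(w):=\langle\delta_0,(H_0-w)^{-1}\delta_0\rangle$$
has a limit $g_0\in\C_+$ as $w\to E_0-v_0$ in $\C_+$. Put
$$\zeta_0=v_0-1/g_0\in\C_+.$$
Fix a compact interval $J\subset I$ with $v_0$ in its interior. Let $\beta_0$ be the uniform law on $J$, and let $\alpha_\gamma$ be the uniform law on $J-i\gamma$.

\subsection{A result in one variable}
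We first find a law on $J$ which, seen from points near $\zeta_0$, is almost indistinguishable from $\alpha_\gamma$.

\begin{lemma}\label{L:moments}
For small $\gamma>0$ there are probability measures $\beta_\gamma\leq2\beta_0$ such that the functions
$$L_\gamma(\zeta)=\int\log(v-\zeta)\,d(\alpha_\gamma-\beta_\gamma)(v),\qquad\zeta\in\C_+,$$
are bounded uniformly in $\gamma$ and have the following property. For every $K$ there is $r>0$, independent of $\gamma$, such that
$$|L_\gamma(\zeta)-L_\gamma(\zeta_0)|\leq C\gamma^{2K},\qquad|\zeta-\zeta_0|\leq r.$$
\end{lemma}
\begin{proof}
Let $\omega(v)=(v-\bar\zeta_0)/(v-\zeta_0)$. On the closed lower half-plane $|\omega|\leq1$ and $\omega'$ is bounded. Hence the numbers
$$a_l=\int\omega^l\,d(\alpha_\gamma-\beta_0),\qquad l\geq0,$$
satisfy $|a_l|\leq Cl\gamma$. Put $a_{-l}=\bar a_l$.

The set $\omega(J)$ is an arc of the unit circle. Let $k\geq1$ and $P=\sum_{|l|\leq k}c_l\omega^l$. Apply Lagrange interpolation to $\omega^kP$ at $2k+1$ equally spaced points of the arc, and average over small rotations of these points. This gives $\sum|c_l|\leq C^k\|P\|_{L_1(\beta_0)}$. So the functional $P\mapsto\sum c_la_l$ has norm at most $\gamma C_0^k$ on this subspace of $L_1(\beta_0)$, where $C_0>1$ depends only on $J$ and $\zeta_0$.

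Take $k=\lfloor\log(1/\gamma)/\log C_0\rfloor$. By the Hahn--Banach theorem there is $\phi$ with $|\phi|\leq1$ and $\int\omega^l\phi\,d\beta_0=a_l$ for $|l|\leq k$. Since $\bar\omega=\omega^{-1}$ on $J$, we may replace $\phi$ by its real part. As $a_0=0$, the measure $\beta_\gamma=(1+\phi)\beta_0$ is a probability measure, and $\alpha_\gamma-\beta_\gamma$ annihilates $1,\omega,\dots,\omega^k$. These functions span the same space as $(v-\zeta_0)^{-l}$, $0\leq l\leq k$. Thus the first $k$ derivatives of $L_\gamma$ vanish at $\zeta_0$.

The two measures have equal masses and bounded densities on bounded segments, so $|L_\gamma|\leq C$ on $\C_+$. The Schwarz lemma now gives
$$|L_\gamma(\zeta)-L_\gamma(\zeta_0)|\leq2C\left|\frac{\zeta-\zeta_0}{\zeta-\bar\zeta_0}\right|^{k+1}.$$
Choose $r$ so that the quotient has modulus at most $C_0^{-2K}$ when $|\zeta-\zeta_0|\leq r$.
\end{proof}

\subsection{The main absorption formula}
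The next lemma says that an absorbing neighbourhood of $y$ confines $\Sigma_y$, whatever the potential is further away.

\begin{lemma}\label{L:pin}
Let $r>0$ and let $a>0$ be sufficiently small. There are $\theta\in(0,a/2]$ and a cube $B=[-b,b]^d\cap\Z^d$ with the following property. Suppose that $\Lambda\supset y+B$, that $W$ is dissipative on $\Lambda$, and that
$$|W(x)-v_0-s|\leq\theta,\qquad x\in y+B,\quad x\neq y,$$
for some $s\in[-4a,4a]-ia$. Then $|\Sigma_y-\zeta_0|\leq r$ for all $z\in\C_+$ with $|z-E_0|\leq a$.
\end{lemma}
\begin{proof}
We may assume that $y=0$ and $W(0)=v_0+s$. Put $w=z-v_0-s$ and $u=(H_{\Lambda,W}-z)^{-1}\delta_0$, so that $\Sigma_0=v_0+s-1/u(0)$. For small $a$, the point $v_0+s-1/g(w)$ is within $r/2$ of $\zeta_0$. With $a$ fixed, it remains to make $u(0)-g(w)$ uniformly small.

By \eqref{ward}, $\frac a2\|\chi_Bu\|^2\leq|u(0)|$, whence $\|\chi_Bu\|\leq2/a$. Let $\chi$ be the indicator of $\{|x|\leq b-1\}$. Then
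$$(H_0-w)\chi u=\delta_0-(W-v_0-s)\chi u+[H_0,\chi]\chi_Bu .$$
The last term is supported in $\{|x|\geq b-1\}$. Apply $(H_0-w)^{-1}$ and evaluate at $0$ to get
$$|u(0)-g(w)|\leq\frac{2\theta}{a^2}+\frac{8d}{a}\big\|\chi_{\{|x|\geq b-1\}}(H_0-w)^{-1}\delta_0\big\|.$$
Since $w$ ranges over a compact subset of $\C_+$, the right side tends to zero uniformly as $\theta\to0$ and $b\to\infty$.
\end{proof}

\begin{prop}\label{P:absorb}
For every $K\geq1$ there are a cube $B$ and constants $a,\rho,C>0$ with the following property. For each small $\gamma>0$ there are an admissible pair $(Y,A)$ and a number $c_\gamma\in\C$ such that
\begin{equation}\label{absorb}
\big|\E\Phi_\Lambda(Y-i\gamma\chi_A,z)-\E\Phi_\Lambda(V,z)-c_\gamma|\Lambda|\big|\leq C\gamma^K|\Lambda|
\end{equation}
for every finite union of blocks $\Lambda$ and every $z\in\C_+$ with $|z-E_0|\leq a$.
\end{prop}
\begin{proof}
Take $r$ from Lemma~\ref{L:moments}, and then $a,\theta,B$ from Lemma~\ref{L:pin}, with $[v_0-5a,v_0+5a]\subset J$. Let $n=K\log(1/\gamma)\geq1$, and define the entire function
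$$\varphi(s)=\frac1a\sqrt{\frac n\pi}\int_{-2a}^{2a}e^{-n(s-t)^2/a^2}\,dt.$$
We have $0\leq\varphi\leq1$ on $\R$ and $\varphi\geq\frac12$ on $[-a,a]$. Moreover,
\begin{equation}\label{cutoff}
\varphi(\pm4a)\leq e^{-4n},\qquad|\varphi(t-i\tau)|\leq e^n\varphi(t)\quad(t\in\R,\ 0\leq\tau\leq a).
\end{equation}

Let $\xi$ be uniformly distributed on $[-\theta,\theta]^{B\setminus\{0\}}$. For real $s$, let $m_s$ be the law of the vector $(v_0+s+\xi(x))_{x\in B\setminus\{0\}}$. Since $\mu$ dominates a multiple of Lebesgue measure on $J$, there is $\rho_0>0$ such that $2\rho_0\,m_s\otimes\beta_0\leq\mu^B$ whenever $|s|\leq4a$. Here the second factor refers to the centre of $B$. Put
$$\kappa=\frac{\rho_0}{8a}\int_{-4a}^{4a}\varphi(s)\,m_s\,ds,\qquad
\pi_\gamma=\mu^B+\kappa\otimes(\alpha_\gamma-\beta_\gamma).$$
Then $\kappa\otimes\beta_\gamma\leq\mu^B$, so $\pi_\gamma$ is a probability measure on dissipative potentials. Sample it independently on all blocks, and write the result as $Y-i\gamma\chi_A$. The law of $Y$ on a block is $\mu^B+\kappa\otimes(\beta_0-\beta_\gamma)\leq2\mu^B$. The centre of a block lies in $A$ with probability $\|\kappa\|\geq\rho_0/8=:\rho$. Thus $(Y,A)$ is admissible.

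Fix a block of $\Lambda$ with centre $y$, and any dissipative potential on the rest of $\Lambda$. By \eqref{schur},
$$
\int\Phi_\Lambda\,d(\pi_\gamma-\mu^B)=\|\kappa\|L_\gamma(\zeta_0)+\frac{\rho_0}{8a}\,\E_\xi\int_{-4a}^{4a}\varphi(s)f(s)\,ds,
$$
where $f(s)=L_\gamma(\Sigma_y)-L_\gamma(\zeta_0)$, and $\Sigma_y$ is computed with the potential $v_0+s+\xi$ on the punctured block. The function $f$ is holomorphic near the closed lower half-plane, and $|f|\leq C$ there. By Lemmas~\ref{L:moments} and~\ref{L:pin}, $|f|\leq C\gamma^{2K}$ on $[-4a,4a]-ia$.

Move the contour to the other three sides of the rectangle $[-4a,4a]-i[0,a]$. By \eqref{cutoff}, the vertical sides contribute $O(e^{-3n})$ and the bottom contributes $O(e^n\gamma^{2K})$. Both are $O(\gamma^K)$, uniformly in $\Lambda$, $z$ and the exterior potential. Replacing $\mu^B$ by $\pi_\gamma$ one block at a time, we obtain \eqref{absorb} with $c_\gamma=\|\kappa\|L_\gamma(\zeta_0)/|B|$.
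\end{proof}

\section{Regularity of the density of states}

\subsection{Smoothness}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Fix $E_0\in I+(-2d,2d)$ and $j\geq1$, and let $K=5j$. Take $B,a,\rho$ from Proposition~\ref{P:absorb}, and then $U$ from Proposition~\ref{P:ucp}. We may assume that $U\subset(E_0-a/2,E_0+a/2)$. Let $E\in U$, let $h>0$ be small, and put $\gamma=h^{1/10}$. Let $(Y,A)$ be the pair given by Proposition~\ref{P:absorb}, and let $\Lambda$ be a large cube made of blocks.

Let $X$ be the set of $x\in\Lambda$ which lie within distance $\log(1/\gamma)$ of $\Z^d\setminus\Lambda$, or at which \eqref{observe} fails for some $u$. Then $\E|X|\leq2\gamma^K|\Lambda|$ for large $\Lambda$. Put $A'=(A\cap\Lambda)\cup X$ and $W=Y-i\gamma\chi_{A'}$. By \eqref{schur},
\begin{equation}\label{repair}
\E\big|\im\Phi_\Lambda(W,z)-\im\Phi_\Lambda(Y-i\gamma\chi_A,z)\big|\leq2\pi\gamma^K|\Lambda|,\qquad z\in\C_+.
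\end{equation}

Extend $u\in\ell_2(\Lambda)$ by zero. On $\Lambda$ we have $r_u\leq2\chi_{A'}|u|+|(H_{\Lambda,W}-E)u|$. Square \eqref{observe} and sum over $x\in\Lambda\setminus X$. Each site is counted $O(\log^d(1/\gamma))$ times, and $X\subset A'$. Hence, for small $\gamma$,
$$\|u\|\leq\gamma^{-2}\big(\|\chi_{A'}u\|+\|(H_{\Lambda,W}-E)u\|\big).$$
Lemma~\ref{L:gap} now gives, for $0<\eta\leq h$,
$$|\Delta_h^j\Phi_\Lambda(W,E+i\eta)|\leq C_j|\Lambda|(h\gamma^{-5})^j=C_j|\Lambda|h^{j/2},$$
where $W$ is held fixed while the differences are taken.

Combine this with \eqref{repair} and \eqref{absorb}. The constant $c_\gamma$ is annihilated by $\Delta_h^j$, and $\gamma^K=h^{j/2}$. Passing to the limit in \eqref{NfromPhi}, we find that $|\Delta_h^jN(E)|\leq Ch^{j/2}$ uniformly for $E\in U$. By Lemma~\ref{L:differences}, $N$ is of class $C^k$ near $E_0$ for every $k<j/2$. As $E_0$ and $j$ are arbitrary, the theorem follows.
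\end{proof}

\subsection{Analyticity}
For an analytic density no special configuration is needed around a site, since the contours of its neighbours can always be deformed. We can therefore put absorption at every site and sum the errors in a convergent expansion.

Let $p$ be as in Theorem~\ref{T:analytic}. After a translation, $E_0=0$. Choose $0<a\leq1$ so that the strip contains $\{|\im v|\leq2a\}$, and let $\Gamma$ be the line $\im v=-a$, oriented to the right. Put
$$T=32d^2/a,\qquad R=16T\cdot10^{5d},\qquad\gamma=10^{-k},$$
where $k$ is a large integer. Constants denoted by $C$ do not depend on $k$.

\begin{lemma}\label{L:analytic}
For large $k$ there are a probability measure $\alpha$ on the line $\im v=-\gamma$ and a function $q$, holomorphic on $\im v\geq-2a$, such that:
\begin{enumerate}[{\rm(i)}]
\item on this half-plane $|q(v)|\leq(8/9)^k|v+iR|^{-2}$, and $|q(v)|\leq\gamma^{5d}$ if also $|v|\leq T$;
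\item $\int F\,d\alpha=\int_\Gamma F(v)(p+q)(v)\,dv$ for every $F$ which is bounded and holomorphic on the closed lower half-plane.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\phi(v)=v/(v+iR)$ and
$$P=\sum_{l=k}^{2k}\binom{2k}{l}\phi^l(1-\phi)^{2k-l},\qquad q(v)=9^{-k}\frac{P(v)}{(v+iR)^2}.$$
On $\im v\geq-2a$ we have $|\phi|\leq1$ and $|1-\phi|\leq2$. Hence $|P|\leq(8|\phi|)^k$ and $|1-P|\leq(8|1-\phi|)^k$. Since $|\phi|\leq2T/R$ for $|v|\leq T$, this proves (i).

Let $\tilde p=p+2\re q$ on $\R$. For $|v|\geq100R$ we have $|1-P|\leq0.08$, so $2\re q\geq9^{-k}v^{-2}$. On $[-100R,100R]$, the density $p$ is bounded below and $q\to0$ uniformly as $k\to\infty$. Thus $\tilde p(v)\geq9^{-k}(1+v^2)^{-1}$ on $\R$ for large $k$. The function $\overline{q(\bar v)}$ is holomorphic and $O(|v|^{-2})$ in the lower half-plane, so Cauchy's theorem gives
$$\int_\R F\tilde p\,dv=\int_\R F(p+q)\,dv=\int_\Gamma F(p+q)\,dv.$$
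Closing the contour upwards shows that $\int_\Gamma q\,dv=0$. So $\tilde p$ is a probability density.

Now consider
$$\Psi(\zeta)=\frac1{\pi i}\int_{\im v=-2a}\frac{p(v)\,dv}{v-\zeta}+2q(\zeta).$$
It is bounded and holomorphic on $\im\zeta\geq-a$, it satisfies $|\Psi'(\zeta)|\leq C(1+|\re\zeta|)^{-2}$ there, and $\re\Psi=\tilde p$ on $\R$. Since $C\gamma\leq9^{-k}$ for large $k$, the function $t\mapsto\re\Psi(t-i\gamma)$ is nonnegative. Let $\alpha$ be the measure with this density on $\R-i\gamma$. Poisson's formula for $\re\Psi$ shows that $\tilde p$ is the convolution of this density with the Poisson kernel of width $\gamma$. Poisson's formula for $F$ then gives $\int F\tilde p\,dv=\int F\,d\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:analytic}]
Let $\sigma$ be the complex measure $-q(v)\,dv$ on $\Gamma$. It has mass zero and total variation at most $1$. For a cube $\Lambda$ containing $0$ and $x$, and for $z\in\C_+$, Lemma~\ref{L:analytic} gives
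\begin{equation}\label{expansion}
\E G_\Lambda(0,x;z)=\sum_{X\subset\Lambda}I_X(z),\qquad
I_X(z)=\int G_{\Lambda,W}(0,x;z)\,d\sigma^Xd\alpha^{\Lambda\setminus X}(W).
\end{equation}
Here $\im W\leq-\gamma$ everywhere, so each $I_X$ is holomorphic on $\im z>-\gamma$. We estimate it in two ways for $|z|<\gamma/2$.

\emph{Decay in the size of $X$.} Split $X\setminus\{0,x\}$ according to the parity of the sum of the coordinates, and let $Z$ be the larger part. Then $|Z|\geq|X|/2-1$, and no two sites of $Z$ are adjacent. Let $Z'$ be the set of their neighbours in $\Lambda$. At the sites of $Z'\setminus X$, replace $\alpha$ by $(p+q)\,dv$ on $\Gamma$. This does not change $I_X$ on $\C_+$, and hence does not change it on $\im z>-\gamma$. It multiplies the total variation by at most $C^{|Z|}$, and now $\im W=-a$ on $Z'$.

Eliminating the sites of $Z$, we see that $G_{\Lambda,W}(0,x;z)$ is a matrix element of the inverse of
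\begin{equation}\label{effective}
H_{\Lambda\setminus Z,W}-z-\sum_{y\in Z}\frac{\psi_y\langle\psi_y,\cdot\rangle}{W(y)-z}.
\end{equation}
Let each $W(y)$, $y\in Z$, range over $\{\im v\leq-a\}\cup\{|v|\geq T\}$. The terms with $\im W(y)\leq-a$ make a nonpositive contribution to the imaginary part of \eqref{effective}. The others contribute at most $(2/T)\,4d^2\chi_{Z'}=\frac a4\chi_{Z'}$, which is outweighed by the absorption on $Z'$. So the imaginary part of \eqref{effective} is at most $-\gamma/2$. Consequently $G_{\Lambda,W}(0,x;z)$ is holomorphic and bounded by $2/\gamma$ on this range.

For each $y\in Z$ we may therefore deform $\Gamma$ to the boundary of the set $\{\im v\geq-a,\ |v|\leq T\}$, on which $|q|\leq\gamma^{5d}$. This yields
\begin{equation}\label{size}
|I_X(z)|\leq2\gamma^{-1}(C\gamma^{5d})^{|X|/2-1}.
\end{equation}

\emph{Decay in the extent of $X$.} Let $L=L(X)$ be the length of a shortest lattice path from $0$ to $x$ which visits all of $X$. Write
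$$G_{\Lambda,W}(0,x;z)=i\int_0^\infty\langle\delta_0,e^{-it(H_{\Lambda,W}-z)}\delta_x\rangle\,dt.$$
The integrand has modulus at most $e^{-\gamma t/2}$. Expand it in a Dyson series in $H_0$. The term of order $l$ is bounded by $(2dt)^l/l!$. It is a sum over paths of length $l$ from $0$ to $x$, and each summand depends only on the potential along its path. Since $\sigma$ has mass zero, the terms with $l<L$ vanish after integration over $W$. For $t\leq L/(12d)$ the remaining terms sum to at most $2^{1-L}$. Splitting the $t$-integral at this point gives
\begin{equation}\label{extent}
|I_X(z)|\leq C\gamma^{-1}e^{-4c\gamma L(X)},\qquad c=1/(96d).
\end{equation}

\emph{Summation.} Take the geometric mean of \eqref{size} and \eqref{extent}. We have $L(X)\geq|x|$. We also have $L(X)\geq\sum_{i=1}^n|x_i-x_{i-1}|$ for some ordering $x_1,\dots,x_n$ of $X$, where $x_0=0$. Since $\sum_ye^{-c\gamma|y|}\leq C\gamma^{-d}$, it follows that
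$$\sum_{X\subset\Lambda}|I_X(z)|\leq C_\gamma e^{-c\gamma|x|}\sum_{n\geq0}\big(C\gamma^{5d/4}\gamma^{-d}\big)^n .$$
Fix $k$ so large that the series converges. Then \eqref{expansion} continues $\E G_\Lambda(0,x;\cdot)$ to the disc $|z|<\gamma/2$, with a bound $C'e^{-c\gamma|x|}$ independent of $\Lambda$. On $\C_+$ these functions converge to $\E G(0,x;\cdot)$ as $\Lambda\uparrow\Z^d$. Vitali's theorem gives the required continuation and bound. Finally, $\E G(0,0;\cdot)$ is the Stieltjes transform of $\nu$. So $\nu$ has the real analytic density $\pi^{-1}\im\E G(0,0;E)$ near $E_0$.
\end{proof}

\end{document}
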